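\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Ll}{\mathcal L}
\newcommand{\Ss}{\mathcal S}
\newcommand{\pol}{\mathsf a}
\newcommand{\di}{\nabla\cdot}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\skw}{\mathrm{skw}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
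\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Existence and non-uniqueness of global weak solutions to the\\ Ericksen--Leslie equations with inertia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional Ericksen--Leslie equations with director inertia, unit-norm constraint and full Leslie stress have a global weak solution for every initial datum of finite energy. The Ericksen stress carries no defect measure. The solution is continuous in the energy space and obeys the energy equality outside a set of times of arbitrarily small measure. For a dense set of data, infinitely many weak solutions obey the energy equality throughout a given time interval. Both results also hold in three dimensions for a class of penalized director and $Q$-tensor models. The proof starts from an energy-variational solution with integrable regularity weight and converts its defect into director waves.
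\end{abstract}

\tableofcontents

\section{Introduction}

A nematic liquid crystal is a fluid of elongated molecules that locally share a preferred direction. In the theory of Ericksen~\cite{Er} and Leslie~\cite{Le}, this direction is a unit vector field $d$, the director. It is coupled to the velocity $v$ and the pressure $p$ by the balances of linear and angular momentum. With $\dot f=\partial_tf+(v\cdot\nabla)f$, the equations with one elastic constant read
\begin{subequations}\label{EL}
\begin{align}
\dot v+\nabla p+\di(\nabla d^T\nabla d)&=\di T^L, & \di v&=0,\label{ELa}\\
(I-d\otimes d)(\sigma\ddot d-\Delta d)+q&=0, & |d|&=1.\label{ELb}
\end{align}
\end{subequations}
Here $\sigma>0$ is the moment of inertia of the director, and
\begin{align*}
q&=\dot d-(\nabla v)_\skw d+\lambda(I-d\otimes d)(\nabla v)_\sym d,\qquad
T^L=T^D+\lambda(d\otimes q)_\sym+(d\otimes q)_\skw,\\
T^D&=(\mu_1+\lambda^2)\big(d\cdot(\nabla v)_\sym d\big)d\otimes d+\mu_4(\nabla v)_\sym+(\mu_5+\mu_6-\lambda^2)\big(d\otimes(\nabla v)_\sym d\big)_\sym,
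\end{align*}
with $\mu_4>0$, $\mu_1+\lambda^2\ge0$ and $\mu_5+\mu_6-\lambda^2\ge0$. We impose periodic boundary conditions. Smooth solutions satisfy
\begin{equation}\label{energy}
\E(t)+\int_0^t\D=\E(0),\quad \E=\frac12\int_\Omega|v|^2+\sigma|\dot d|^2+|\nabla d|^2,\quad \D=\int_\Omega T^D:\nabla v+|q|^2 .
\end{equation}
This law bounds the Ericksen stress $\nabla d^T\nabla d$ only in $L^1$, which is the central difficulty of the existence theory.

Most analytical work sets $\sigma=0$, so that the director equation is parabolic. Lin and Liu~\cite{LL} constructed weak solutions after replacing the constraint by a penalty. With the constraint, weak solutions were obtained in two dimensions in~\cite{LLW,HLW}, and for a simplified three-dimensional system with directors in a hemisphere in~\cite{LW}. Lasarzik and Reiter~\cite{LR} treated \eqref{EL} with $\sigma=0$ in three dimensions by means of \emph{energy-variational solutions}. Such a solution may violate the momentum equation by an amount controlled by an energy defect $E-\E\ge0$ times a regularity weight $\K$ of the test function. The concept extends to many systems without compactness~\cite{ALR}, and the defect can be made arbitrarily small~\cite{ELS}. This raises the question whether it can be removed.

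For $\sigma>0$ the director obeys a wave equation. Nothing is smoothed, and both oscillations and concentrations of $\nabla d$ propagate. Classical solutions are known locally in time and for small data~\cite{JL,CW}, and large-data weak solutions are known for one-dimensional Poiseuille flow~\cite{CHL}. For the $Q$-tensor counterpart of Qian and Sheng~\cite{QS}, there are small-data results~\cite{DZ} and, for an inviscid version, dissipative solutions~\cite{FRSZ}. We know of no existence result for weak solutions with general large data in more than one space dimension.

We give such a result by removing the defect of an energy-variational solution. The argument has two parts.
\begin{itemize}
\item An extra stress of arbitrarily small mass, placed where the strain rate is largest, makes $\|(\nabla v)_\sym\|_{L^\infty}$ integrable in time. Compactness then propagates, and this extra stress is the only error in the momentum equation.
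\item Up to a pressure, the error can be replaced by the Ericksen stress of actual director waves. We excite a faint wave by resonance and amplify it with a straining flow that travels with a few thin wave fronts. The wave gains energy of order one, while the flow is arbitrarily small in $H^1$.
\end{itemize}
The director equation is solved exactly throughout.

The second part is a convex integration scheme. Its outline, including the construction of non-unique initial data, follows De~Lellis and Sz\'ekelyhidi~\cite{DS}. Passing from generalized to weak solutions goes back to~\cite{SW} for the Euler equations. Stresses carried by thin sets are related to the Mikado flows of~\cite{DaS} and their concentrated versions in~\cite{MS,BMS}. In contrast with the Navier--Stokes solutions of~\cite{BV}, our solutions are shown to have finite dissipation. We also use geometric optics~\cite{Lax}, the conservation of wave action~\cite{BG}, and propagation of compactness in the spirit of~\cite{LM}.

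Section~\ref{sec:pre} contains the results and the theory of the director equation. Section~\ref{sec:reg} constructs and smooths the energy-variational solution. Section~\ref{sec:wave} removes its defect and completes the proofs.

\section{Preliminaries, main results, and director equation}\label{sec:pre}

Let $\Omega=\R^n/a\mathbb Z^n$ with $a>0$ and $n\in\{2,3\}$. We write $\|\cdot\|_s$ for the norm of $L^s(\Omega)$ and $L^2_{\rm sol}$ for the solenoidal fields in $L^2$. Matrices carry the Frobenius norm, $(\nabla v)_{ij}=\partial_jv_i$, and divergences are taken row by row. The total variation of a measure $R$ is $\|R\|$. By $J_\ell$ we denote mollification in space at scale $\ell$ with a nonnegative radial kernel of compact support. The regularity weight is
\[
\K(v)=\|(\nabla v)_\sym\|_\infty .
\]
Korn's inequality gives $\|\nabla v\|_s\le C_s\K(v)$ for $s<\infty$.

\subsection{Main results}

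\begin{definition}[Weak solutions]
Let $n=2$ and $a\times b=a_1b_2-a_2b_1$. A \emph{datum of finite energy} is a triple $(v_0,d_0,d_1)\in L^2_{\rm sol}\times H^1\times L^2$ with $|d_0|=1$ and $d_0\cdot d_1=0$. A \emph{weak solution} of \eqref{EL} on $[0,T]$ is a pair $(v,d)$ with $|d|=1$ and
\[
(v,d,\dot d)\in C([0,T];L^2_{\rm sol}\times H^1\times L^2),\qquad v\in L^2(0,T;H^1),
\]
that attains the datum, satisfies \eqref{ELa} against smooth solenoidal test fields, and satisfies
\[
\sigma\big(\partial_t(d\times\dot d)+\di(v\,d\times\dot d)\big)+d\times q=\di(d\times\nabla d)
\]
in distributions. A weak solution on $[0,\infty)$ is one on every $[0,T]$.
\end{definition}

\begin{theorem}[Existence]\label{thm:ex}
Let $n=2$ and $\delta>0$. For every datum of finite energy there are a weak solution of \eqref{EL} on $[0,\infty)$ and an open set $\mathcal I\subset(0,\infty)$ of measure at most $\delta$ such that
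\[
\E(t)+\int_0^t\D=\E(0)\quad\text{for }t\notin\mathcal I,\qquad
\E(t)+\int_0^t\D\le\E(0)+\delta\quad\text{for }t\in\mathcal I .
\]
\end{theorem}

\begin{theorem}[Non-uniqueness]\label{thm:nu}
Let $n=2$ and $T>0$. For a dense set of data of finite energy there are infinitely many weak solutions of \eqref{EL} on $[0,T]$ that satisfy \eqref{energy} for all $t\in[0,T]$.
\end{theorem}

We prove both theorems for a more general system with an order parameter $\phi$ in $\R^m$:
\begin{subequations}\label{sys}
\begin{align}
&\partial_tv+\di(\Sigma-S)+\nabla p=0,\qquad \di v=0,\label{mom}\\
&\dot\phi=\psi,\qquad \dot\psi=\Delta\phi-W'(\phi)-\gamma\big(\psi-\B(\phi)\nabla v\big).\label{dir}
\end{align}
\end{subequations}
Here $\gamma>0$ and
\[
\Sigma=v\otimes v+\nabla\phi^T\nabla\phi,\qquad S=\Cc(\phi)\nabla v-\gamma\B(\phi)^T\psi,\qquad \Cc=\A+\gamma\B^T\B .
\]
We assume the following.
\begin{enumerate}
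\item[(H1)] The linear maps $\A(\phi):\R^{n\times n}\to\R^{n\times n}$ and $\B(\phi):\R^{n\times n}\to\R^m$ are bounded $C^1$ functions of $\phi$ with bounded derivatives. The map $\A$ is symmetric, and $\A X:X\ge\nu|X_\sym|^2$ with $\nu>0$.
\item[(H2)] $W\in C^2$, $W\ge0$ and $|W''(\phi)|\le C(1+|\phi|^2)$.
\item[(H3)] For each $\phi$ there is a trace-free matrix $X$ with $\B(\phi)X\ne0$.
\end{enumerate}
We write $U=(v,\phi,\psi)\in\Hh=L^2_{\rm sol}\times H^1\times L^2$ and $Y=(\nabla\phi,\psi)$, and put
\[
\E=\frac12\|v\|_2^2+\E_d,\quad \E_d=\frac12\|Y\|_2^2+\int_\Omega W(\phi),\quad
\D=\int_\Omega\A\nabla v:\nabla v+\gamma|\psi-\B\nabla v|^2 .
\]
A weak solution is a function $U\in C([0,T];\Hh)$ with $v\in L^2(0,T;H^1)$ that satisfies \eqref{mom} against solenoidal fields and \eqref{dir} in distributions.

If $m=1$, $W=0$ and the coefficients are $2\pi$-periodic, we also admit $\phi\in k\cdot x+H^1(\Omega)$ with a fixed $k\in(2\pi/a)\mathbb Z^n$. This changes nothing below, since gradients, differences and periodic functions of such $\phi$ are periodic.

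\begin{theorem}\label{thm:gen}
Let $n\in\{2,3\}$ and assume (H1)--(H3). Then the conclusions of Theorems~\ref{thm:ex} and~\ref{thm:nu} hold for \eqref{sys} with data in $\Hh$.
\end{theorem}

\begin{proof}[Reduction of Theorems~\ref{thm:ex} and~\ref{thm:nu} to Theorem~\ref{thm:gen}]
The scaling $x=\sqrt\sigma x'$, $t=\sigma t'$, $v=v'/\sqrt\sigma$ gives $\sigma=1$. By~\cite{BZ}, a map in $H^1_{\rm loc}(\R^2;\mathbb S^1)$ has an angle in $H^1_{\rm loc}$. Hence $d_0=(\cos\phi_0,\sin\phi_0)$ with $\phi_0\in k\cdot x+H^1(\Omega)$. Put $d=(\cos\phi,\sin\phi)$, $d^\perp=(-\sin\phi,\cos\phi)$ and
\[
\gamma=1,\qquad W=0,\qquad \A(\phi)\nabla v=T^D,\qquad \B(\phi)X=d^\perp\cdot(X_\skw-\lambda X_\sym)d .
\]
Then $\dot d=\psi d^\perp$, $q=(\psi-\B\nabla v)d^\perp$ and $T^L=S$, so \eqref{sys} yields \eqref{EL} with the same $\E$ and $\D$. The hypotheses hold, with any skew $X\neq0$ in (H3).
\end{proof}

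\begin{remark}[Three-dimensional models]
Let $\hat\phi=h(|\phi|)\phi$ be a smooth truncation, where $h>0$, $h=1$ on an arbitrarily large interval $[0,s_0]$, and $h(s)=c/s$ for large $s$. Theorem~\ref{thm:gen} covers the following models.
\begin{itemize}
\item The Qian--Sheng model with quartic Landau--de Gennes potential and viscosities that saturate at large $|Q|$ and satisfy (H1). Here $\B(Q)X=X_\skw\hat Q-\hat QX_\skw-c_1X_\sym$ on trace-free $X$, with $c_1\ne0$.
\item A Ginzburg--Landau penalization of \eqref{EL}. Here $T^D$ is evaluated at $\hat d$, and $\B(d)X=X_\skw\hat d-\lambda(I-\hat d\otimes\hat d)X_\sym\hat d+\chi(d)X_\sym e_1$. The last term ensures (H3); $\chi$ is smooth, $\chi(0)\ne0$, and its support may be arbitrarily small.
\end{itemize}
Moreover, planar solutions of \eqref{EL} solve the three-dimensional equations. So uniqueness under the energy equality fails for \eqref{EL} in three dimensions as well.
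\end{remark}

\begin{remark}[What is not proved]
We do not obtain the energy inequality at the times in $\mathcal I$, and we do not know whether $\mathcal I=\emptyset$ is possible for every datum. Existence for general $\mathbb S^2$-valued directors is not covered either, because we use well-posedness of the director equation in the energy space.
\end{remark}

\subsection{Auxiliary lemmata}

We regard forces as functionals on smooth solenoidal fields, so that gradients count as zero. The residual of the momentum equation is
\[
\N(U)=\partial_tv+\di(\Sigma-S).
\]
A force $f$ is measured by
\[
|f|_*=\inf\Big\{\int_\Omega\tr R:\ R\in L^1\text{ symmetric},\ R\ge0,\ f+\di R=0\Big\}.
\]
This quantity is subadditive and positively homogeneous.

\begin{lemma}\label{lem:norm}
For solenoidal $\varphi$ we have $|\langle f,\varphi\rangle|\le|f|_*\K(\varphi)$. Moreover, $|\di X|_*\le5\|X\|_1$ for symmetric $X$, and $|\di X|_*\le C_s\|X\|_s$ for arbitrary $X$ and $1<s<\infty$. In particular, $|f|_*\le C\|f\|_{H^{-1}}$ if $f$ has mean zero.
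\end{lemma}

\begin{proof}
The first bound follows from $|R|\le\tr R$. For the second take $R=|X|I-X$. For the third let $u$ be the solenoidal part of $\Delta^{-1}\di X$. Then $\di X=2\di(\nabla u)_\sym$ as forces, and $\|\nabla u\|_s\le C_s\|X\|_s$.
\end{proof}

Let $\mathcal V$ be the set of $v\in L^\infty(0,T;L^2_{\rm sol})$ with $\K(v)\in L^1(0,T)$.

\begin{lemma}[Director equation]\label{lem:dir}
Let $v\in\mathcal V$ and $(\phi_0,\psi_0)\in H^1\times L^2$.
\begin{enumerate}
\item[(i)] Equation \eqref{dir} has a unique solution in $L^\infty(0,T;H^1\times L^2)$. It is continuous in time, and
\begin{equation}\label{dirE}
\frac{d}{dt}\E_d=-\int_\Omega\nabla\phi^T\nabla\phi:(\nabla v)_\sym-\gamma\int_\Omega\psi\cdot(\psi-\B\nabla v).
\end{equation}
\item[(ii)] Let $(\tilde\phi,\tilde\psi)$ be a solution with drift $\tilde v\in\mathcal V$, and $e=\|\phi-\tilde\phi\|_2+\|\psi-\tilde\psi\|_{H^{-1}}$. Then
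\[
e(t)\le C\Big(e(0)+\int_0^t\|v-\tilde v\|_\infty\Big),
\]
where $C$ depends only on bounds for the data and for the drifts in $\mathcal V$.
\item[(iii)] Let $v_k$ be bounded in $\mathcal V$, with $\K(v_k)\le\kappa\in L^1(0,T)$ and $v_k\to v$ in $L^1(0,T;H^1)$. If the data converge in $H^1\times L^2$, then the solutions converge in $C([0,T];H^1\times L^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For smooth $v$, \eqref{dir} is a linear wave equation perturbed by a locally Lipschitz map $H^1\to L^2$. By \eqref{dirE}, its solution is global and bounded in terms of $\int\K(v)$. Smoothing $v$ and passing to a weak limit gives a solution for $v\in\mathcal V$.

To prove \eqref{dirE} for any bounded solution, apply $J_\ell$ to the equations and compute the derivative of $\frac12\|J_\ell Y\|_2^2$. The transport terms are
\[
-\int_\Omega(v\cdot\nabla\psi)\cdot J_\ell^2\psi\qquad\text{and}\qquad\int_\Omega(v\cdot\nabla\phi)\cdot\Delta J_\ell^2\phi .
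\]
Both have the following form, with a radial kernel $k$:
\[
\int_\Omega(v\cdot\nabla f)\cdot(k*f)=\frac14\int_\Omega\int_{\R^n}|f(x)-f(y)|^2\,(v(x)-v(y))\cdot\nabla k(x-y)\,dy\,dx .
\]
As in~\cite{CP}, we use $|(v(x)-v(y))\cdot(x-y)|\le\K(v)|x-y|^2$. It bounds the two quadratic forms by $C\K(v)\|\psi\|_2^2$ and $C\K(v)\|\nabla\phi\|_2^2$, uniformly in $\ell$. For smooth $\psi$ and $\phi$ they tend to $0$ and to $-\int\nabla\phi^T\nabla\phi:(\nabla v)_\sym$, and by density this holds in general. Also $\frac d{dt}\int W(\phi)=\int W'(\phi)\cdot\psi$, since $\partial_t\phi\in L^1(0,T;L^2)$. Dominated convergence gives \eqref{dirE}. Continuity of $\E_d$ and weak continuity imply strong continuity.

For (ii), which contains uniqueness, write the equations for the differences with drift $v$. Test them with $\phi-\tilde\phi$ and with $g=(1-\Delta)^{-1}(\psi-\tilde\psi)$. The wave terms add up to $\int g\cdot(\phi-\tilde\phi)$. The transport terms give $\int\nabla g^T\nabla g:\nabla v\le\K(v)\|\nabla g\|_2^2$. The source $(v-\tilde v)\cdot\nabla\tilde\phi$ in $L^2$, and the sources $\di((v-\tilde v)\tilde\psi)$ and $\B(\tilde\phi)\nabla(v-\tilde v)$ in $H^{-1}$, are bounded by $C\|v-\tilde v\|_\infty$. Finally,
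\[
\|(\B(\phi)-\B(\tilde\phi))\nabla v\|_{6/5}+\|W'(\phi)-W'(\tilde\phi)\|_{6/5}\le C(1+\|\nabla v\|_3)\|\phi-\tilde\phi\|_2 .
\]
Gronwall's lemma proves (ii).

In (iii), interpolation gives $v_k\to v$ in $L^1(0,T;L^\infty)$. By (ii) and the energy bound, $\phi_k\to\phi$ in $L^4$ and $Y_k\rightharpoonup Y$ in $L^2$, uniformly in time. By dominated convergence, $\nabla\phi(\nabla v_k)_\sym$ and $\B(\phi_k)\nabla v_k$ converge in $L^1(0,T;L^2)$. Subtract the identities \eqref{dirE} and expand around $Y$. The terms linear in $Y_k-Y$ tend to zero, so
\[
\|Y_k(t)-Y(t)\|_2^2\le2\int_0^t\kappa\|Y_k-Y\|_2^2+o(1)
\]
uniformly in $t$. Gronwall's lemma concludes the proof.
\end{proof}

\section{Regularized system}\label{sec:reg}

Fix $M\ge1$. Let $\beta:[0,T]\to[0,1]$ be measurable and bounded away from zero on compact subsets of $(0,T]$.

\begin{definition}
A \emph{regularized solution} is a function $U\in C([0,T];\Hh)$ with $v\in\mathcal V\cap L^2(0,T;H^1)$ that satisfies \eqref{dir} and $\N(U)=\di R$. Here $R(t)$ is a weakly* measurable family of symmetric matrix measures. We require that
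\[
L(t):=\E(0)-\E(t)-\int_0^t\D
\]
is absolutely continuous and that, almost everywhere,
\begin{equation}\label{work}
\|R\|\le\beta,\qquad L'\ge M\|R\|,\qquad L'\ge\beta\,(\K(v)-M-1).
\end{equation}
\end{definition}

\begin{remark}[Energy-variational structure]
Let $E=\E+\sup\beta$. Then $E+\int_0^t\D$ is nonincreasing, and $|\langle\N(U),\varphi\rangle|\le\K(\varphi)(E-\E)$. So $(U,E)$ is an energy-variational solution in the sense of~\cite{LR}, adapted to \eqref{sys}. Its special feature is that the weight of $v$ itself is integrable.
\end{remark}

\begin{proposition}\label{prop:reg}
For each $U_0\in\Hh$ there is a continuous, strictly increasing function $\omega$ with $\omega(0)=0$ and the following property. For every $\eps\in(0,1]$, there are regularized solutions with datum $U_0$ both for $\beta=\eps$ and for $\beta=\min\{\eps,\sqrt\omega\}$.
\end{proposition}

The proof occupies the next two subsections.

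\subsection{\textit{A priori} estimates}

Let $V_k$ be the space of solenoidal trigonometric polynomials of degree at most $k$. Choose an even $s=s_k$ so large that
\[
K_k(v)=\Big(\frac1{|\Omega|}\int_\Omega|(\nabla v)_\sym|^s\Big)^{1/s}\quad\text{satisfies}\quad K_k\le\K\le\Big(1+\frac1k\Big)K_k\quad\text{on }V_k .
\]
Put
\[
m_k=\beta\min\{1,(K_k-M)_+\},\qquad R_k=\frac{m_k}{|\Omega|K_k^{s-1}}|(\nabla v)_\sym|^{s-2}(\nabla v)_\sym ,
\]
with $R_k=0$ if $K_k=0$. Then $\|R_k\|_1\le m_k$ and $\int R_k:\nabla v=m_kK_k$.

We seek $v_k(t)\in V_k$, starting from the projection of $v_0$, such that $\N(U_k)=\di R_k$ on $V_k$. Here $(\phi_k,\psi_k)$ solves \eqref{dir} with drift $v_k$ and the given datum. By Lemma~\ref{lem:dir}, the right-hand side of this functional differential equation is causal, continuous, and bounded on bounded sets. Schauder's theorem gives a local solution. It is global because
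\begin{equation}\label{galE}
\E(U_k(t))+\int_0^t\D(U_k)+L_k(t)=\E(U_k(0)),\qquad L_k(t)=\int_0^tm_kK_k .
\end{equation}
Thus $U_k$ is bounded in $L^\infty(0,T;\Hh)$, $v_k$ in $L^2(0,T;H^1)$, and $\partial_tU_k$ in $L^2(0,T;H^{-3})$, independently of $k$ and $\beta$.

The initial values lie in a compact subset of $\Hh$. If $t_j\to0$, then along a subsequence any choice of such solutions has $U_{k_j}(0)$ converging strongly and $U_{k_j}(t_j)$ converging weakly to the same limit. By weak lower semicontinuity of $\E$, there is therefore a function $\omega$ as in the proposition, independent of $k$ and $\beta$, with
\[
L_k(t)\le\E(U_k(0))-\E(U_k(t))\le\omega(t).
\]
For both choices of $\beta$ we get $\beta\ge\min\{\eps,\sqrt{L_k}\}$. Since $L_k'\ge\beta(K_k-M-1)_+$,
\begin{equation}\label{Kbound}
\int_0^T(K_k-M-1)_+\le\frac{\E(U_0)}\eps+2\sqrt{\E(U_0)} .
\end{equation}

\subsection{Converging subsequences}

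Along a subsequence, $U_k(t)\rightharpoonup U(t)$ for every $t$, $\phi_k\to\phi$ in $C([0,T];L^4)$, and $v_k\to v$ strongly in $L^2(0,T;L^2)$ and weakly in $L^2(0,T;H^1)$. Also $m_k$ and $R_k$ converge weakly* to limits with $\|R\|\le\bar m\le\beta$.

Weak lower semicontinuity gives $\K(v(t))\le\liminf K_k(t)$ for every $t$. By \eqref{Kbound} and Fatou's lemma, $v\in\mathcal V$. By dominated convergence $(\K(v)-K_k)_+\to0$ in $L^1(0,T)$, so
\begin{equation}\label{liminf}
\liminf_kL_k(t)\ge\int_0^t\bar m\,\K(v).
\end{equation}
The limit satisfies \eqref{dir} and $\N(U)=\di(R-Z)$, where $Z$ is the weak* limit of $\nabla(\phi_k-\phi)^T\nabla(\phi_k-\phi)$. For almost every $t$,
\[
\|Z(t)\|\le z(t):=\limsup_k\big(\|v_k(t)-v(t)\|_2^2+\|Y_k(t)-Y(t)\|_2^2\big).
\]
Test the limit equation with $J_\ell^2v$, use $\K(J_\ell^2v)\le\K(v)$, let $\ell\to0$, and add \eqref{dirE}. This gives
\[
L(t)\le\int_0^t(\bar m+z)\K(v).
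\]
On the other hand, \eqref{galE} and the lower semicontinuity of $\int\D$ give
\[
\tfrac12z(t)+\liminf_kL_k(t)\le L(t),\qquad \limsup_kL_k(t)\le L(t).
\]
With \eqref{liminf} we obtain $z(t)\le2\int_0^tz\K(v)$, and hence $z=0$. It follows that $Z=0$ and $L_k(t)\to L(t)=\int_0^t\bar m\K(v)$.

The inequalities $L_k'\ge Mm_k$ and $L_k'\ge\beta(K_k-M-1)$ now pass to the limit and give \eqref{work}. Since $L$ is continuous, so is $\E$, and $U$ is strongly continuous. Proposition~\ref{prop:reg} is proved.

\subsection{Smoothing of the velocity}

The viscosity depends on $\phi$, and we need errors that are small uniformly in time. For this we use a small gain of regularity.

\begin{lemma}\label{lem:gain}
Let $U$ be a regularized solution and $0<t_1<T$. There are $C,\varsigma>0$ such that, for all $t\in[t_1,T]$ and $\ell\in(0,1]$, one can write $v(t)=v_1+v_2$ with
\[
\ell\|\nabla v_1\|_2+\|v_2\|_2\le C\ell^\varsigma .
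\]
\end{lemma}

\begin{proof}
Put $\Phi=1+\|\nabla v\|_2^2+\K(v)\in L^1(0,T)$. Let $t_1/2\le s<t$ with $\Phi(s)<\infty$, and $\bar v=v(s)$. Subtract \eqref{dirE} from the definition of $L$, and then subtract the momentum equation tested with $\bar v$ (first mollified). This gives
\[
\frac12\|v(t)-\bar v\|_2^2+\int_s^t\!\!\int_\Omega S:\nabla(v-\bar v)+L(t)-L(s)\le\int_s^t\!\!\int_\Omega\Sigma:(\nabla v-\nabla\bar v)_\sym+(t-s)\K(\bar v).
\]
Let $\beta\ge\beta_0>0$ on $[t_1/2,T]$. Since $\Sigma\in C([0,T];L^1)$, it is the sum of a uniformly bounded field and a field of $L^1$ norm at most $\beta_0/2$. Now (H1), \eqref{work} and Young's inequality give
\begin{equation}\label{morrey}
\|v(t)-v(s)\|_2^2+\int_s^t\Phi\le C_0(t-s)\Phi(s),
\end{equation}
with $C_0\ge1$. So $F(h)=\int_{t-h}^t\Phi$ satisfies $F\le C_0hF'$ for $h\le t_1/2$. Hence $F(h)\le Ch^\varsigma$ with $\varsigma=1/C_0$.

If $\ell^2\le t_1/2$, choose $s\in(t-\ell^2,t)$ with $\ell^2\Phi(s)\le F(\ell^2)$, take $v_1=v(s)$, and use \eqref{morrey}. For larger $\ell$ take $v_1=0$.
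\end{proof}

A \emph{trajectory} on $[t_0,T]$ is a function $U\in C([t_0,T];\Hh)$ that satisfies \eqref{dir} and whose velocity lies in $L^2(t_0,T;H^1)$, is smooth on $(t_0,T]\times\Omega$, and has constant mean. By Lemma~\ref{lem:norm}, its residual is continuous on $(t_0,T]$ with respect to $|\cdot|_*$.

\begin{lemma}\label{lem:smooth}
Let $U$ be a regularized solution. Let $t_0\in[0,T)$ satisfy $L(t_0)=0$ and $\|R(t)\|\to0$ as $t\searrow t_0$. For every $\eta>0$ there is a trajectory $\hat U$ on $[t_0,T]$ with $\hat U(t_0)=U(t_0)$ and the following properties.
\begin{enumerate}
\item[(i)] The function $\hat L(t)=\E(U(t_0))-\E(\hat U(t))-\int_{t_0}^t\D(\hat U)$ satisfies $|\hat L-L|\le\eta$.
\item[(ii)] $|\N(\hat U)(t)|_*\to0$ as $t\searrow t_0$, and for all $t\in(t_0,T]$,
\[
|\N(\hat U)(t)|_*\le5\esssup_{(t-\eta,t)\cap(t_0,T)}\|R\|+\eta,\qquad\int_{t_0}^t|\N(\hat U)|_*\le5\int_{t_0}^t\|R\|+\eta .
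\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\in C^1([t_0,T];[0,1])$ with $\ell(t_0)=0$ and $\ell'>0$ on $(t_0,T]$. Write $J=J_{\ell(t)}$. As forces,
\[
\partial_t(Jv)=\di JR+g,\qquad g=\ell'\,\partial_\ell J_\ell v+\di J(S-\Sigma).
\]
An integration by parts in $J(\Cc(\phi)\nabla v)$ shows that $g\in C((t_0,T];L^2)$.

Take a locally finite smooth partition of unity $(\chi_i)$ on $(t_0,T]$ and backward mollifiers $j_i$ in time. Put $\mathcal Mf=\sum\chi_i(j_i*f)$ and $\hat v=\mathcal M(Jv)$. We take the widths of the $j_i$ below $\eta$ and so small that only times after $t_0$ enter, that $\mathcal M\|R\|$ is within $\eta/10$ of $\|R\|$ in $L^1(t_0,T)$, and that
\[
\|\hat v-Jv\|_{C^1}\le\ell(t),\qquad\partial_t\hat v=\di\mathcal M(JR)+g+g_1,\qquad\|g_1\|_2\le\ell(t).
\]
Here $g_1$ has mean zero. Since $\K(\hat v)\le\K(v)+1$, Lemma~\ref{lem:dir} provides $(\hat\phi,\hat\psi)$. As $\max\ell\to0$, we have $\hat v\to v$ in $L^2(t_0,T;H^1)$ and $\hat U\to U$ in $C([t_0,T];\Hh)$. This gives (i).

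With $X=\Cc(\hat\phi)\nabla\hat v-J(\Cc(\phi)\nabla v)$, the residual is
\begin{align*}
\N(\hat U)={}&\di\mathcal M(JR)-\di X\\
&+g_1+\ell'\partial_\ell J_\ell v+\di(\hat\Sigma-J\Sigma)+\gamma\di\big(\B(\hat\phi)^T\hat\psi-J(\B(\phi)^T\psi)\big).
\end{align*}
The first term is bounded by $5\mathcal M\|R\|$. Note that $\|\partial_\ell J_\ell v\|_{H^{-1}}\le C\|v\|_2$. By Lemma~\ref{lem:norm} and strong continuity, the second line is uniformly small and tends to zero as $t\searrow t_0$, provided the same is true of $\ell'$.

It remains to treat $X$. As the kernel is radial, $v-J_\ell v=k_\ell*\Delta v$ with $k_\ell$ compactly supported and $\|\nabla k_\ell\|_1\le C\ell$. Since $\Delta v=2\di(\nabla v)_\sym$, we get $\|v-J_\ell v\|_\infty\le C\ell\K(v)$. Lemma~\ref{lem:dir}(ii) and the monotonicity of $\ell$ give
\[
\|\hat\phi(t)-\phi(t)\|_2\le C\ell(t).
\]
For any $u$, the usual commutator estimates, with and without integration by parts, give
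\[
\ell\|\nabla Ju\|_2+\|\Cc(\phi)\nabla Ju-J(\Cc(\phi)\nabla u)\|_1\le C\min\{\|u\|_2,\ \ell\|\nabla u\|_2\}.
\]
By Lemma~\ref{lem:gain}, $\|X\|_1\le C\ell(t)^\varsigma$ on each compact subinterval of $(t_0,T]$. Also $\|X\|_2\le C\ell(t)^{-2}$. By interpolation, $\|X\|_s\le C\ell(t)^{\varsigma/2}$ for some $s>1$, and so $|\di X|_*\le C\ell(t)^{\varsigma/2}$.

The constants depend on the subinterval but not on the function $\ell$. We obtain (ii) by taking $\ell'$ small and decaying fast enough as $t\searrow t_0$.
\end{proof}

\section{Removal of the defect}\label{sec:wave}

\subsection{Excitation and amplification of a director wave}

Let $U$ be a trajectory on $[t_0,T]$. Consider a box $(t',t'')\times Q$, where $t_0<t'<t''\le T$ and $Q$ is an open cube. Suppose that $y=y(t,x)$ is smooth on the closed box, that each $y(t,\cdot)$ is a diffeomorphism onto its image, and that
\begin{equation}\label{rays}
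\big(\partial_t+(v+\xi)\cdot\nabla\big)y=0,\qquad\xi=\nabla y_1/|\nabla y_1| .
\end{equation}
Thus $y_1$ solves the eikonal equation and $y$ labels the rays. We regard functions on the box as functions of $(t,x)$ or of $(t,y)$; the symbol $\nabla$ always refers to $x$. Let $O$ be a bounded open set with $\overline O\subset y(t,Q)$ for all $t\in[t',t'']$. Define
\[
c_v=-\tfrac12\big(\di\xi+\xi\cdot\nabla v\,\xi+\gamma\big),\qquad\mu(t,y)=\exp\int_{t'}^tc_v(s,y)\,ds,
\]
and, for vectors $\pol\perp\xi$,
\[
\Ss\pol=-\tfrac12|\nabla y_1|\big(\nabla\phi\,\pol+\gamma\B(\phi)(\pol\otimes\xi)\big).
\]

\begin{lemma}\label{lem:wave}
Assume that the linear map $\Ss$ is nonzero at almost every point of the box. Let $0\le\rho_0\in C_c^\infty(O)$ and $\kappa\in C_c^\infty((t',t'');[0,1])$, and put
\[
\rho=\mu^2\rho_0,\qquad A=\kappa\rho\,\xi\otimes\xi,\qquad a(t)=\int_\Omega\tr A .
\]
For every $\eps>0$ there is a trajectory $\tilde U$ with $\tilde U=U$ on $[t_0,t']$ and $\tilde v-v\in C_c^\infty((t',t'')\times Q)$ such that, at all times,
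\begin{align}
&\|\tilde v-v\|_{H^1}+\|\tilde\phi-\phi\|_2+\|\tilde Y-Y\|_{L^2(\Omega\setminus Q)}\le\eps,\qquad\|\tilde Y-Y\|_2^2\le2a+\eps,\label{w1}\\
&|\E(\tilde U)-\E(U)-a|+|\D(\tilde U)-\D(U)-\gamma a|\le\eps,\label{w2}\\
&|\N(\tilde U)-\N(U)-\di A|_*\le\eps+10\,a\,\mathbf 1_{\{\kappa<1\}} .\label{w3}
\end{align}
\end{lemma}

\begin{proof}
Fix $\eta\in(0,1)$. We use an amplification factor $\Lambda_*$, a spacing $P$, a cell size $r$ and a frequency $N$. By $o(1)$ we denote quantities that vanish uniformly in time when we let $N\to\infty$, $r\to0$, $P\to\infty$ and $\Lambda_*\to\infty$, in this order. A quantity is \emph{small} if it is at most $C\eta+o(1)$, with $C$ independent of all five parameters.

\smallskip
\emph{Step 1: Choice of the polarization.} Choose $\bar t>t'$ with $\kappa=0$ on $[t',\bar t]$. For $\pol\in C_c^\infty((t',\bar t)\times O)$ with $\pol\perp\xi$, put
\[
\Gamma\pol(y)=\int_{t'}^{\bar t}\mu^{-1}\Ss\pol\,dt\in L^2(O;\R^m).
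\]
By the assumption on $\Ss$, there are countably many fields $\pol^i$ such that, for almost every $y\in\supp\rho_0$, some $\Gamma\pol^i(y)$ is nonzero. The operator $\Gamma$ commutes with multiplication by functions of $y$. So the closure of its range contains all finite sums $\sum g_i\Gamma\pol^i$ with bounded measurable $g_i$. Taking the $g_i$ with disjoint supports, we find $\pol_0$ as above and $\alpha_0\in C_c^\infty(O;\R^m)$ with
\begin{equation}\label{seed}
\|\Gamma\pol_0-\alpha_0\|_{L^2(O)}+\big\|\tfrac12|\alpha_0|^2-\rho_0\big\|_{L^1(O)}\le\eta .
\end{equation}

\smallskip
\emph{Step 2: The amplifier.} Around each point $(p_1,p_2)$ of the lattice $r(P\mathbb Z\times\mathbb Z)$, consider the cell in which
\[
\zeta=(y_1-p_1,\,y_2-p_2)/r\in(-\tfrac12,\tfrac12)^2 .
\]
Functions of $\zeta$ are extended by zero outside the cells. For $r\le1/P$, the cells cover a subset of $O$ of measure at most $C/P$.

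Choose $f_1\in C_c^\infty(-\frac14,\frac14)$ with $\int f_1^2=P$. Choose $c<\frac12$ and $f_2\in C_c^\infty((-c,c);[0,1])$ with $\int f_2^2\ge1-\eta$. Put $f(\zeta)=f_1(\zeta_1)f_2(\Lambda_*\zeta_2)$. The mean of $f^2$ over a period of the lattice is
\begin{equation}\label{mean}
\Lambda_*^{-1}\int f_2^2 .
\end{equation}

Let $\Lambda(t)=1+(\Lambda_*-1)\kappa(t)$. Let $\chi_0\in C_c^\infty(O)$ equal one near the $y$-supports of $\pol_0$ and $\alpha_0$. Let $\chi_1\in C_c^\infty((-\frac12,\frac12)^2)$ equal one near $[-\frac14,\frac14]\times[-c,c]$. With $V=|\det\partial x/\partial y|$, define in each cell
\[
\Psi=\frac{\Lambda'}\Lambda\,\chi_0(y)\chi_1(\zeta)\,(y_1-p_1)\int_{p_2}^{y_2}V\,dy_2 .
\]
Let $w_1$ be the field whose components $w_1^i=w_1\cdot\nabla y_i$ are
\[
w_1^1=-V^{-1}\partial_{y_2}\Psi,\qquad w_1^2=V^{-1}\partial_{y_1}\Psi,\qquad w_1^3=0\ \text{ if }n=3.
\]
It is solenoidal, since $\sum_i\partial_{y_i}(Vw_1^i)=0$. Moreover $|w_1|\le C_1r$ and $|\nabla w_1|+|\partial_tw_1|\le C_1$, with $C_1$ independent of $P$ and $r$. As $w_1$ is supported in the cells,
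\[
\|w_1\|_{H^1}+\|\partial_tw_1\|_2=o(1).
\]
Let $(\phi_1,\psi_1)$ solve \eqref{dir} with drift $u=v+w_1$, starting from $(\phi,\psi)(t')$. It equals $(\phi,\psi)$ up to time $\bar t$. By Lemma~\ref{lem:dir}(iii), it differs from $(\phi,\psi)$ by $o(1)$ in $H^1\times L^2$.

Where both cutoffs equal one, we have
\begin{equation}\label{strain}
w_1^1=-\frac{\Lambda'}\Lambda(y_1-p_1),\quad w_1^2=\frac{\Lambda'}\Lambda(y_2-p_2)(1+O(r)),\quad c_u=c_v+\frac{\Lambda'}{2\Lambda}+O(r).
\end{equation}
The last identity follows by differentiating the first in the direction $\xi$. In this region the phase
\[
\Theta=\Lambda(t)(y_1-p_1)\qquad\text{solves}\qquad\partial_t\Theta+u\cdot\nabla\Theta+|\nabla\Theta|=0
\]
exactly. Its rays are the integral curves of $u+\xi$. By \eqref{rays} and \eqref{strain}, a ray starting at $\zeta$ reaches $(\zeta_1/\Lambda,\Lambda\zeta_2(1+O(r)))$. So for small $r$, the rays starting in the support of $f\pol_0$ or $f\alpha_0$ stay where both cutoffs equal one. In the variables $y$, the ray flow has Jacobian $1+O(r)$.

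\smallskip
\emph{Step 3: Resonant excitation.} Put $\pol=f(\zeta)\pol_0$ and
\[
w_2=-N^{-2}\,\di\Big(\frac{\pol\otimes\nabla\Theta-\nabla\Theta\otimes\pol}{|\nabla\Theta|^2}\cos N\Theta\Big).
\]
This field is solenoidal, and
\[
w_2=N^{-1}\pol\sin N\Theta+O(N^{-2}),\qquad\nabla w_2=\pol\otimes\nabla\Theta\cos N\Theta+O(N^{-1}).
\]
By \eqref{mean}, $\|w_2\|_{H^1}+\|\partial_tw_2\|_2=o(1)$. Both $w_1$ and $w_2$ have mean zero, being solenoidal with compact support in $Q$. Let $\tilde U$ be the trajectory with velocity $\tilde v=u+w_2$ that equals $U$ up to time $t'$.

Let $\alpha\in C([t',t''];L^2)$ solve
\begin{equation}\label{ampl}
\big(\partial_t+(u+\xi)\cdot\nabla\big)\alpha=c_u\alpha+\Ss\pol,\qquad\alpha(t')=0 .
\end{equation}
We claim that, as $N\to\infty$ with the other parameters fixed,
\begin{equation}\label{wkb}
\tilde Y-Y_1-(\alpha\otimes\xi,-\alpha)\cos N\Theta\to0\quad\text{in }C([t',t''];L^2).
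\end{equation}
To see this, write \eqref{dir} with drift $u$ as $\Ll_uY=(0,\gamma\B(\phi)\nabla u-W'(\phi))$, where
\[
\Ll_u(G,\psi)=(\partial_t+u\cdot\nabla)(G,\psi)-(\nabla\psi,\di G)+(G\nabla u,\gamma\psi).
\]
This operator is symmetric hyperbolic, and its $L^2$ estimate depends only on $\|\nabla u\|_\infty$. In particular, the estimate for $\Ll_{\tilde v}$ is uniform in $N$. For a function $h$ of one variable, the eikonal equation gives
\[
\Ll_u\big(Xh(N\Theta)\big)=h\,\Ll_uX+N|\nabla\Theta|h'\,\mathsf MX,\qquad\mathsf M(G,\psi)=-(G+\psi\otimes\xi,\ \psi+G\xi).
\]
The map $\mathsf M$ is symmetric with kernel $\{(\alpha\otimes\xi,-\alpha)\}$. So its range is the kernel of $\Pi(G,\psi)=\frac12(G\xi-\psi)$. A direct computation gives
\[
\Pi\,\Ll_u(\alpha\otimes\xi,-\alpha)=\big(\partial_t+(u+\xi)\cdot\nabla-c_u\big)\alpha .
\]

Let $\eps_1>0$. Solving the linear system with smoothed data and source, we find a smooth $Y^\sharp=(G^\sharp,\psi^\sharp)$ with
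\[
\sup_t\|Y^\sharp-Y_1\|_2+\int_{t'}^{t''}\|\Ll_u(Y^\sharp-Y_1)\|_2\le\eps_1 .
\]
Choose a smooth $\B^\sharp(t,x)$ with $\sup_t\|\B^\sharp-\B(\phi_1)\|_2\le\eps_1$, and put
\[
F=|\nabla\Theta|\big(-G^\sharp\pol\otimes\xi,\ \gamma\B^\sharp(\pol\otimes\xi)\big).
\]
Let $\alpha^\sharp$ solve \eqref{ampl} with source $\Pi F$. On the support of $\pol$ we have $\phi_1=\phi$ and $\Lambda=1$, so $\|\alpha^\sharp-\alpha\|_2\le C\eps_1$. For the rest of this step, $C$ is independent of $N$ and $\eps_1$.

Put $X_0=(\alpha^\sharp\otimes\xi,-\alpha^\sharp)$. Since $\Pi(F-\Ll_uX_0)=0$, there is a smooth $X_1\perp\ker\mathsf M$ with $|\nabla\Theta|\mathsf MX_1=F-\Ll_uX_0$. Set
\[
X=Y^\sharp+X_0\cos N\Theta+N^{-1}X_1\sin N\Theta .
\]
Then $\Ll_uX=\Ll_uY^\sharp+F\cos N\Theta+O(N^{-1})$. Because $\pol\cdot\xi=0$,
\[
(\Ll_{\tilde v}-\Ll_u)X=\big(|\nabla\Theta|\,G^\sharp\pol\otimes\xi,\ 0\big)\cos N\Theta+O(N^{-1}).
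\]
Hence $\Ll_{\tilde v}X=\Ll_uY^\sharp+(0,\gamma\B^\sharp\nabla w_2)+O(N^{-1})$. By (H1) and (H2),
\[
\|\tilde Y(t)-X(t)\|_2\le C\eps_1+C\int_{t'}^t\|\tilde\phi-\phi_1\|_6+O(N^{-1}).
\]
Lemma~\ref{lem:dir}(ii) gives $\|\tilde\phi-\phi_1\|_2=O(N^{-1})$. Sobolev's inequality, applied to $\tilde\phi-\phi_1-N^{-1}|\nabla\Theta|^{-1}\alpha^\sharp\sin N\Theta$, then gives
\[
\|\tilde\phi-\phi_1\|_6\le C\|\tilde Y-X\|_2+C\eps_1+O(N^{-1}).
\]
Apply Gronwall's lemma, let $N\to\infty$, and then let $\eps_1\to0$. This proves \eqref{wkb}.

\smallskip
\emph{Step 4: The amplitude.} On $[t',\bar t]$ we have $|\alpha|\le C|f(\zeta)|\int|\Ss\pol_0|\,dt$, and $\alpha(\bar t)=\mu f(\zeta)\Gamma\pol_0$. As $r\to0$, the function $f(\zeta)^2$ converges weakly* to its mean \eqref{mean}. So $\|\alpha\|_2=o(1)$ on $[t',\bar t]$.

After time $\bar t$, by \eqref{strain}, the quantity $\Lambda^{-1/2}\mu^{-1}\alpha$ is constant along rays up to a factor $1+O(r)$. The squared $L^2$ norm of any solution therefore grows at most by the factor $C\Lambda\le C\Lambda_*$, which \eqref{mean} compensates. Using \eqref{seed} to replace $\Gamma\pol_0$ by $\alpha_0$, we see that $\|\alpha-\bar\alpha\|_2$ is small on $[t',t'']$, where
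\[
\bar\alpha=\Lambda^{1/2}\mu\,\alpha_0(y)\,f(\Lambda\zeta_1,\zeta_2/\Lambda).
\]
Since $\Lambda(t'')=1$, we also have $\|\alpha(t'')\|_2=o(1)$. By \eqref{wkb} and Lemma~\ref{lem:dir}(iii), $\tilde U-U=o(1)$ in $\Hh$ on $[t'',T]$.

Put $Z=(\bar\alpha\otimes\xi,-\bar\alpha)\cos N\Theta$ in the box, $Z=0$ elsewhere, and $e=\frac12|Z|^2=|\bar\alpha|^2\cos^2N\Theta$. We have shown that $\|\tilde\phi-\phi\|_2$ and $\|\tilde Y-Y-Z\|_2$ are small. Averaging the oscillations, and using \eqref{seed}, \eqref{mean} and $\Lambda/\Lambda_*=\kappa+o(1)$, we find that $|\int e-a|$ is small. This gives \eqref{w1}.

\smallskip
\emph{Step 5: Energy and stress.} The field $Z$ is bounded in $L^2$, and its support has measure $o(1)$. So $\|Z\|_{3/2}=o(1)$. The functions $Y$ and $\psi-\B\nabla v$ stay in a compact subset of $L^2$ for $t\ge t'$, so their products with $Z$ are $o(1)$ in $L^1$. Expanding the squares gives \eqref{w2}.

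For the same reasons, $\tilde S-S$ is small in $L^{3/2}$ and $\tilde\Sigma-\Sigma-e\,\xi\otimes\xi$ is small in $L^1$. Also $\partial_t(\tilde v-v)$ is small in $L^2$. By Lemma~\ref{lem:norm}, it remains to estimate
\[
\big|\di\big((e-\kappa\rho)\,\xi\otimes\xi\big)\big|_* .
\]
This is always at most $10a$ plus a small quantity.

Suppose now that $\kappa(t)=1$. Let $\varpi$ be the $P$-periodic extension of $\Lambda_*f_1(\Lambda_*\,\cdot)^2$, which has mean one. Then $\frac12|\bar\alpha|^2=\frac12\mu^2|\alpha_0|^2\varpi(y_1/r)f_2(\zeta_2)^2$. Up to an error that is small in $L^1$,
\[
e-\rho=\rho\,\big(\varpi(y_1/r)-1\big)+\tfrac12|\bar\alpha|^2\cos2N\Theta .
\]
Both terms have the form $g\,h(y_1)$, the second one cell by cell, where $h$ oscillates rapidly around zero. Gradients count as zero and $(\xi\otimes\xi-I)\nabla y_1=0$. Therefore
\[
\di\big(g\,h(y_1)\,\xi\otimes\xi\big)=h(y_1)\,\di\big(g\,(\xi\otimes\xi-I)\big).
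\]
The right-hand side is bounded and tends to zero weakly, uniformly in time, as $r\to0$ for the first term and as $N\to\infty$ for the second. So it tends to zero in $H^{-1}$, and \eqref{w3} follows from Lemma~\ref{lem:norm}.

Finally we fix $\eta,\Lambda_*,P,r,N$, in this order, so that all errors together are below $\eps$.
\end{proof}

\subsection{Reduction of the defect}

A \emph{strict subsolution} on $[t_0,T]$ is a trajectory $U$ together with a defect $b\in C([t_0,T])$ such that
\[
b(t_0)=0,\qquad|\N(U)(t)|_*<b(t)\quad\text{for }t>t_0 .
\]
Its \emph{margin} is $b-|\N(U)|_*$, and its \emph{balance} is
\[
H(t)=\E(t)+b(t)+\int_{t_0}^t(\D+\gamma b).
\]
The term $\gamma b$ is the dissipation that the defect will cause once it has become a wave.

\begin{proposition}\label{prop:step}
Let $(U,b)$ be a strict subsolution, let $\chi\in C([t_0,T];[0,1])$ vanish near $t_0$, and let $\eta>0$. There is a strict subsolution $(\tilde U,\tilde b)$ with the same balance that agrees with $(U,b)$ near $t_0$ and satisfies
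\[
\|\tilde v-v\|_{H^1}+\|\tilde\phi-\phi\|_2\le\eta,\qquad\|\tilde Y-Y\|_2^2\le\chi b+\eta,\qquad\big|\tilde b-(1-\chi/n)b\big|\le\eta .
\]
At times of distance at least $\eta$ from $\supp\chi$, we have $\tilde v=v$, and the margin decreases by at most $\eta$.
\end{proposition}

\begin{proof}
Choose $t_1>t_0$ such that $\chi=0$ near $[t_0,t_1]$. Choose $\theta\in(0,\eta)$ such that the margin exceeds $2\theta$ on $[t_1,T]$. At finitely many times take almost optimal fields in the definition of $|\N(U)|_*$. Mollify them, join them by a partition of unity in time, and add a multiple of $I$. This gives a continuous field $R\ge0$ on $[t_1,T]\times\Omega$ with
\[
\int_\Omega\tr R=b-\theta,\qquad|\N(U)+\di R|_*\le\theta/4 .
\]
Extend $v$ smoothly, and $U$ with it, slightly beyond $T$.

Divide $\Omega$ into cubes of side $h$. For each cube, divide $[t_1,T]$ into windows of length at most $\tau$, letting the last window end after $T$. We use different interior division points for different cubes. In this proof, $o(1)$ refers to $\tau\to0$ followed by $h\to0$.

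In each box pick a point with time at most $T$. At that point, let $\bar\rho=\chi\tr R/n$ and let $\xi_0$ be a unit eigenvector for the largest eigenvalue of $R$. The piecewise constant field $\bar A=\bar\rho\,\xi_0\otimes\xi_0$ satisfies
\begin{equation}\label{Abar}
\bar A\le R+o(1)I,\qquad\int_\Omega\tr\bar A=\frac\chi n(b-\theta)+o(1).
\end{equation}
We apply Lemma~\ref{lem:wave} successively in the boxes with $\bar\rho>0$. The boxes are disjoint, so the velocity in each is still $v$ when its turn comes.

In a box $(t',t'')\times Q$, solve
\[
\partial_ty_1+v\cdot\nabla y_1+|\nabla y_1|=0,\qquad y_1(t',x)=\xi_0\cdot x,
\]
by characteristics. Complete $y_1(t')$ to orthonormal coordinates, and transport these along the rays. For small $\tau$, depending only on $v$, this gives \eqref{rays} with $\xi=\xi_0+O(\tau)$ and $\mu=1+O(\tau)$. The map $\xi_0\mapsto\xi(t,x)$ is $C^1$-close to the identity, and hence a diffeomorphism of the sphere.

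We check the assumption on $\Ss$. At a fixed point $(t,x)$, consider the unit vectors $\xi$ with
\[
\nabla\phi\,\pol+\gamma\B(\phi)(\pol\otimes\xi)=0\qquad\text{for all }\pol\perp\xi .
\]
They form an algebraic subset of the sphere. If it were the whole sphere, comparing $\xi$ with $-\xi$ would give $\B(\pol\otimes\xi)=0$ whenever $\pol\perp\xi$. These matrices span the trace-free matrices, which contradicts (H3). So the subset has measure zero. By Fubini's theorem, for almost every $\xi_0$ the map $\Ss$ is nonzero almost everywhere. An arbitrarily small change of $\xi_0$ thus ensures the assumption for the current $\phi$.

Let $\rho_0$ be $\bar\rho$ times a cutoff that equals one on all but a fraction $h$ of $Q$ at time $t'$. For small $\tau$, the rays from a neighbourhood of its support stay in $Q$. Let $\kappa=1$ except very near $t'$ and $t''$, so that at each time in $[t_1,T]$ at most one of the treated cubes has $\kappa<1$. The sum $A$ of the resulting fields satisfies $\|A-\bar A\|_1=o(1)$ uniformly in time. The last terms in \eqref{w3} add up to $O(h^n)$.

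Take $\eps$ in Lemma~\ref{lem:wave} so small that the accumulated errors are $o(1)$. The final trajectory $\tilde U$ satisfies the first two estimates of the proposition. With $a=\int\tr A$, \eqref{w3} and \eqref{Abar} give
\[
|\N(\tilde U)|_*\le|\N(U)+\di R|_*+|\di(A-R)|_*+o(1)\le b-a-\tfrac34\theta+o(1)
\]
on $[t_1,T]$.

Define $\tilde b$ by requiring the balance to be unchanged. This is a linear Volterra equation with a continuous solution. By \eqref{w2},
\[
(b-\tilde b)+\gamma\int_{t_0}^t(b-\tilde b)=a+\gamma\int_{t_0}^ta+o(1),
\]
so $\tilde b=b-a+o(1)$. Hence $(\tilde U,\tilde b)$ is strict, and \eqref{Abar} gives the estimate for $\tilde b$. The last assertion follows from \eqref{w3}, because no treated box contains such a time when $\tau<\eta$.
\end{proof}

\subsection{Convergence to the weak formulation}

\begin{proposition}\label{prop:lim}
Let $(U,b)$ be a strict subsolution on $[t_0,T]$ with balance $H$. There are infinitely many weak solutions of \eqref{sys} with datum $U(t_0)$ such that
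\[
\E(t)+\int_{t_0}^t\D=H(t)\qquad\text{for all }t\in[t_0,T].
\]
\end{proposition}

\begin{proof}
Starting from $(U,b)$, apply Proposition~\ref{prop:step} repeatedly to obtain $(U_j,b_j)$. Write $B_j=\max b_j$. In step $j$ take $\chi=1$ wherever $b_j\ge B_j/2$, and take $\eta_j\le\min\{B_j/12,2^{-j}\eta\}$. Then
\[
B_{j+1}\le\tfrac34B_j,\qquad\|Y_{j+1}-Y_j\|_2^2\le2B_j .
\]
So $U_j$ converges in $C([t_0,T];\Hh)$, $v_j$ converges in $L^2(t_0,T;H^1)$, and $|\N(U_j)|_*\to0$ uniformly. All terms in \eqref{sys} and in the balance pass to the limit.

The limit $U_\infty$ satisfies $\|v_\infty-v\|_2+\|\phi_\infty-\phi\|_2\le2\eta$. Moreover $(v_\infty,\phi_\infty)\ne(v,\phi)$. Otherwise $U_\infty=U$, and equality of the balances would force $b=0$. Letting $\eta\to0$ gives infinitely many solutions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
\emph{Existence.} It suffices to work on $[0,1]$ with $\mathcal I\subset(0,1)$. One then concatenates solutions on the intervals $[j,j+1]$ with tolerances $2^{-j-1}\delta$.

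Let $M=1+20\gamma e^\gamma$, and choose $\eps\in(0,1]$ with $8(1+\gamma)\eps\le\delta$. Let $U$ be a regularized solution with $\beta=\min\{\eps,\sqrt\omega\}$. If $L(1)=0$, then $R=0$ by \eqref{work}, and $U$ is a weak solution with $\mathcal I=\emptyset$.

Otherwise let $t_*<1$ be the last zero of $L$. Choose
\[
0\le t_0\le t_*<t_1<t_2<t_3<1,\qquad t_3-t_0\le\delta,
\]
with $t_0<t_*$ unless $t_*=0$. In both cases $\|R(t)\|\to0$ as $t\searrow t_0$. Let $0<\eta<\min\{\eps,t_2-t_1\}$. Replace $U$ on $[t_1,1]$ by a regularized solution starting from $U(t_1)$ with $\beta=\eta$. The result is again a regularized solution. Apply Lemma~\ref{lem:smooth} to it, and define
\[
b_1=|\N(\hat U)|_*+\eta(t-t_0),\qquad F=\hat L-b_1-\gamma\int_{t_0}^tb_1 .
\]
On $[t_2,1]$ we have $b_1\le7\eta$ and $L\ge L(t_1)>0$. Since $L(t_1)$ does not depend on $\eta$, Lemma~\ref{lem:smooth} and \eqref{work} give, for small $\eta$,
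\[
|F-L|\le\frac{5\gamma}ML+(8+2\gamma)\eta\le\tfrac12e^{-\gamma}L\qquad\text{on }[t_2,1].
\]
Let $\vartheta$ be continuous and nondecreasing, with $\vartheta=0$ on $[t_0,t_2]$ and $\vartheta=1$ on $[t_3,1]$. Let $b_2$ solve $b_2+\gamma\int_{t_0}^tb_2=\vartheta F$. Since $\vartheta L$ is nondecreasing,
\begin{align*}
b_2(t)&=\vartheta F(t)-\gamma\int_{t_0}^te^{-\gamma(t-s)}\vartheta F(s)\,ds\\
&\ge\vartheta L(t)\Big[1-\tfrac12e^{-\gamma}-(1-e^{-\gamma})\big(1+\tfrac12e^{-\gamma}\big)\Big]\ge0 .
\end{align*}
Thus $(\hat U,b_1+b_2)$ is a strict subsolution, with balance
\[
H=\E(U(t_0))-(1-\vartheta)F .
\]
This equals $\E(U(t_0))$ for $t\ge t_3$. Since $\hat L\ge-\eta$ and $b_1\le7\eps$, it never exceeds $\E(U(t_0))+\delta$.

On $[0,t_0]$, the function $U$ is a weak solution that satisfies the energy equality. Continue it by a solution from Proposition~\ref{prop:lim}. This proves existence with $\mathcal I=(t_0,t_3)$.

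\smallskip
\emph{Non-uniqueness.} Let $U_0\in\Hh$ and $\delta>0$, and choose $\eps\in(0,1]$ with $10\eps<\delta^2e^{-\gamma(T+1)}$. On $[0,T+1]$, apply Proposition~\ref{prop:reg} with $M=1$ and $\beta=\min\{\eps,\sqrt\omega\}$. Then apply Lemma~\ref{lem:smooth} with $t_0=0$ and $\eta=\eps$. We obtain a trajectory with $|\N(\hat U)|_*\le6\eps$.

Choose $s\in(0,1)$ with $\|\hat U(s)-U_0\|_{\Hh}\le\delta$. For $t\ge s$ define $b$ by
\[
b(t)+\gamma\int_s^tb=\delta^2+\hat L(t)-\hat L(s).
\]
Since $L$ is nondecreasing and $|\hat L-L|\le\eps$, we have $b\ge\delta^2e^{-\gamma(T+1)}-4\eps>6\eps$. Extend $b$ to $[0,s]$ so that $(\hat U,b)$ is a strict subsolution. Its balance is constant on $[s,T+1]$.

Now apply Proposition~\ref{prop:step} repeatedly, but only near time $s$. In step $j\ge1$, take $\chi(s)=1$ and support $\chi$ within distance $2^{-j}$ of $s$, in an interval on which $b_j\le2b_j(s)$. Take $\eta_j\le\min\{2^{-j}\delta,2^{-j},b_j(s)/12\}$. Make $\eta_j$ so small that the margin on $\{t\ge s+2^{1-j}\}$ loses at most the fraction $2^{-j}$. Then
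\[
b_{j+1}(s)\le\tfrac34b_j(s),\qquad\|Y_{j+1}-Y_j\|_2^2+|b_{j+1}-b_j|\le Cb_j(s).
\]
Hence $(U_j,b_j)$ converges uniformly to a pair $(U_\infty,b_\infty)$ with
\[
b_\infty(s)=0,\qquad\|U_\infty(s)-U_0\|_{\Hh}\le C\delta .
\]
On every compact subset of $(s,T+1]$, the velocity changes only finitely often and the margin stays bounded away from zero. So $(U_\infty,b_\infty)$ is a strict subsolution on $[s,s+T]$ with constant balance. By Proposition~\ref{prop:lim}, the datum $U_\infty(s)$ has infinitely many weak solutions that satisfy the energy equality on an interval of length $T$. Since $U_0$ and $\delta$ were arbitrary, such data are dense.
\end{proof}

\end{document}
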